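\documentclass[a4paper,12pt]{article}

\usepackage[text={6.5in,9.5in},centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,mathtools,enumerate}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\bR{\mathbb R}
\def\bE{\mathbb E}
\def\bP{\mathbb P}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\e{\varepsilon}
\def\hM{\widehat M}

\title{The blow-up curve of the wave equation\\ under superlinear random perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent This article concerns the stochastic wave equation on the line, in which a space-time white noise is multiplied by $|u|^{\alpha}$ with $\alpha>1$. The solution exists below a random blow-up curve $t=\zeta(x)$. We first show that $\zeta'=\pm1$ outside a set of Hausdorff dimension less than one. Thus almost every blow-up point is characteristic, whereas such points are isolated for the deterministic semilinear equation. Next, we show that the curve contains no segment of a light ray, and hence is nowhere monotone. Finally, we prove that the blow-up exponent has the self-similar value $1/(\alpha-1)$ at all non-characteristic points, which are dense, and is strictly smaller at almost every point.
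\end{abstract}

\tableofcontents

\section{Introduction}

The random field theory of stochastic partial differential equations, founded in \cite{Walsh86,Dalang99}, gives global solutions when the coefficients are Lipschitz. If the coefficient $\sigma(u)$ of the noise grows faster than linearly, the noise alone may destroy the solution in finite time. For the one-dimensional heat equation with space-time white noise and $\sigma(u)=u^\alpha$, the critical exponent is $3/2$; see \cite{Mueller91,Mueller00,Salins25}. For the wave equation, Mueller \cite{Mueller97} obtained global solutions when $\sigma$ grows at most like $|u|(\log|u|)^{1/2-\e}$, and other logarithmic conditions appear in \cite{MS21,HT26}. In the opposite direction, blow-up in the mean-square sense was studied in \cite{Chow09}, and blow-up caused by a drift in \cite{FN22}. Mueller and Richards \cite{MR14} asked whether a power $\sigma$ can make the wave equation blow up. The analogous ordinary equation was treated in \cite{GLMNS17}, and the preprint \cite{Deng19} states that blow-up has positive probability under conditions on the initial data. These works on the wave equation ask \emph{whether} blow-up occurs. We know of no result that describes \emph{where} and \emph{how fast} a wave blows up when the cause is the noise.

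\medskip

For the deterministic equation $u_{tt}=u_{xx}+|u|^{p-1}u$, these two questions are the core of the theory. Since waves travel with finite speed, the solution is defined on a region $\{t<\zeta(x)\}$, where $\zeta$ is either identically infinite or $1$-Lipschitz. The graph of $\zeta$ is the \emph{blow-up curve}. A point $x$ is \emph{non-characteristic} if, for some $\kappa<1$,
\begin{equation}\label{nonchar}
\zeta(y)\ge \zeta(x)-\kappa|y-x|\quad\text{for all $y$ near $x$},
\end{equation}
and it is \emph{characteristic} otherwise. Caffarelli and Friedman \cite{CF85} initiated the study of the regularity of $\zeta$. For general data, Merle and Zaag proved that the blow-up rate is self-similar at non-characteristic points \cite{MZ05}, that these points form an open set on which $\zeta$ is $C^1$ \cite{MZ08}, and that characteristic points are isolated \cite{MZ12}.

Here we take up the same two questions for the equation
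\begin{equation}\label{SWE}
\begin{dcases}
\frac{\partial^2u}{\partial t^2}(t,x)=\frac{\partial^2u}{\partial x^2}(t,x)+|u(t,x)|^\alpha\,\dot W(t,x), & t>0,\ x\in\bR,\\
u(0,x)=u_0(x),\quad \frac{\partial u}{\partial t}(0,x)=v_0(x), & x\in\bR,
\end{dcases}
\end{equation}
where $\alpha>1$, $\dot W$ is a space-time white noise, and $u_0,v_0$ are deterministic and continuous. Let $w$ be the solution of the free wave equation with these data, and let $G_t(x)=\frac12 1_{\{|x|<t\}}$. For $\sigma_N(u)=(|u|\wedge N)^\alpha$, the equation
\[
u_N(t,x)=w(t,x)+\int_0^t\int_\bR G_{t-s}(x-y)\,\sigma_N(u_N(s,y))\,W(ds,dy)
\]
has a unique continuous solution \cite{CN88,Walsh86}. Write $\Gamma(t,x)=\{(s,y);\,s\ge0,\ |x-y|\le t-s\}$ for the backward cone. The (maximal) {\bf solution} of \eqref{SWE} is defined by $u=u_N$ on the $N$-th set in the union
\begin{equation}\label{def-D}
\cD\coloneqq\bigcup_{N\ge1}\Big\{(t,x);\ \sup_{\Gamma(t,x)}|u_N|<N\Big\}\eqqcolon\{(t,x);\ 0\le t<\zeta(x)\}.
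\end{equation}
As before, $\zeta$ is either identically infinite or $1$-Lipschitz. Our theorems describe the solution on the event $\Omega_*=\{\zeta<\infty\}$. This event has positive probability for all non-zero data, and probability one if the data are also periodic, for instance $u_0=1$, $v_0=0$ (see Remark \ref{rem-occurs}).

\medskip

The table compares the known deterministic picture with the one obtained below.

\begin{center}
\begin{tabular}{|l||c|c|}\hline
Forcing term & $|u|^{p-1}u$ & $|u|^\alpha\dot W$\\ \hline\hline
Characteristic points & isolated \cite{MZ12} & almost every point\\ \hline
Non-characteristic points & open set \cite{MZ08} & dense, of dimension $<1$\\ \hline
Blow-up curve & $C^1$ with $|\zeta'|<1$, except & $|\zeta'|=1$ a.e.,\\
 & at isolated points \cite{MZ08,MZ12} & nowhere monotone\\ \hline
Exponent at & $2/(p-1)$, in local & $1/(\alpha-1)$\\
non-characteristic points & averaged norms \cite{MZ05} & \\ \hline
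Exponent at a.e.\ point & $2/(p-1)$ & less than $1/(\alpha-1)$\\ \hline
\end{tabular}
\end{center}

Our method has a parallel in the work of Balan, Huang, Wang, Xia and Yuan \cite{BHWXY23}, who studied spatial averages for $\sigma(u)=u$ and a rough noise. Their argument rests on the relations
\begin{equation}\label{key}
D_{r,y}u(t,x)=u(r,y)\,v^{(r,y)}(t,x),\qquad v^{(r,y)}(t,x)=2G_{t-r}(x-y)\,v^{(r,y)}(t,x),
\end{equation}
where $D$ is the Malliavin derivative and $v^{(r,y)}$ solves the equation started from a Dirac velocity at $(r,y)$. In words, a perturbation of the noise starts a new copy of the equation, driven by independent noise and confined to a forward cone. For an exploding solution we cannot work with $Du$, and we use three properties, the first of which resembles \eqref{key}:\\
(i) given the noise outside a forward cone, the solution inside is a new copy of the equation, and every rectangle with lightlike sides can be rescaled to a unit square (Lemma \ref{lem-restart});\\
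(ii) since $2G$ is an indicator, a shift of the noise proportional to $\sigma(u)$ is passed on without loss to the forward cone, and can be used to make the data of the new copy large (Proposition \ref{prop-unif});\\
(iii) for the same reason, the bracket of $u(t,x)$ is the mass of $\Gamma(t,x)$ under a single random measure, and this mass obeys a differential inequality (Proposition \ref{prop-growth}).

The data of the new copy are random, and they are unbounded near the blow-up curve. The main work is therefore to obtain estimates which require \emph{no upper bound} on the data.

\medskip

To formulate the results, we set
\[
\beta=\frac1{\alpha-1},\qquad U(t,x)=\sup_{\Gamma(t,x)}|u|,\qquad
\lambda(x,y)=\sqrt{(y-x)^2-(\zeta(y)-\zeta(x))^2}.
\]
Thus $\lambda(x,y)$ is the Minkowski length, or proper length, of a chord of the blow-up curve.

\begin{theorem}[Lightlike blow-up]\label{thm-null}
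There exists $\gamma\in(0,\frac14)$, depending only on $\alpha$, such that the following statements hold almost surely on $\Omega_*$.
\begin{enumerate}[{\rm a)}]
\item For every $T>0$ there is a finite random $C$ such that, for all $\delta\in(0,1]$ and all non-overlapping intervals $[x_i,y_i]\subset[-T,T]$ of length at most $\delta$,
\[
\sum_i\lambda(x_i,y_i)\le C\delta^\gamma.
\]
\item There is a set $\cE\subset\bR$ of Hausdorff dimension at most $1-\gamma/2$ such that, for every $x\notin\cE$, the derivative $\zeta'(x)$ exists and equals $1$ or $-1$. In particular, every $x\notin\cE$ is characteristic.
\end{enumerate}
\end{theorem}

\begin{theorem}[No light segments]\label{thm-seg}
Almost surely on $\Omega_*$,
\[
|\zeta(x)-\zeta(y)|<|x-y|\quad\text{for all }x\ne y.
\]
Moreover, $\zeta$ is monotone on no interval, and the non-characteristic points are dense.
\end{theorem}

\begin{theorem}[Blow-up rate]\label{thm-rate}
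The following statements hold almost surely on $\Omega_*$.
\begin{enumerate}[{\rm a)}]
\item For all $T,\e>0$ there is a finite random $C$ such that
$U(t,x)\le C(\zeta(x)-t)^{-\beta-\e}$ for $|x|\le T$ and $0\le t<\zeta(x)$.
\item At every non-characteristic point $x$,
\[
\lim_{t\uparrow\zeta(x)}\frac{\log U(t,x)}{|\log(\zeta(x)-t)|}=\beta.
\]
\item With $\gamma$ and $\cE$ as in Theorem \ref{thm-null}, at every $x\notin\cE$,
\[
\limsup_{t\uparrow\zeta(x)}\frac{\log U(t,x)}{|\log(\zeta(x)-t)|}\le\frac{2+\gamma}{2+2\gamma}\,\beta<\beta.
\]
\end{enumerate}
\end{theorem}

For Theorem \ref{thm-null}, we show that between two of its points the curve departs from the chord with a conditional probability that is bounded below. Each subdivision then removes a fixed fraction of the expected proper length. This last step is the Hellinger affinity argument of Kakutani \cite{Kakutani48}, and the resulting picture resembles the random distribution functions of Dubins and Freedman \cite{DF67}. Theorem \ref{thm-seg} combines the same uniform estimates with the continuity of martingales. Theorem \ref{thm-rate} comes from a bound for $u$ in terms of the proper time left before blow-up.

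Several tools are classical. The two-parameter martingale view of the wave equation is that of \cite{CW75,Walsh86,CN88}. The proof of the maximal inequality in Lemma \ref{lem-mart} adapts Walsh's argument for strong martingales \cite{Walsh79}. Steering a solution by the noise into a state from which it blows up is a familiar strategy; see \cite{dBD05} for the Schr\"odinger equation.

\medskip

Section \ref{sec-prelim} develops the estimates, ending with two statements on the position of the blow-up curve inside a rectangle. The three theorems are proved in Section \ref{sec-main}.

We put $q=2\alpha$, so that $q\beta=2\beta+2$. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$. For a planar set $A$ we write $[\varphi]_A=(\int_A|\varphi|^q)^{1/q}$, and we let $S_t=[0,t]^2$. Constants $c,C$ may change from line to line, and may always depend on $\alpha$.

\section{Preliminary estimates}\label{sec-prelim}

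We shall use two standard inequalities. A continuous local martingale $Y$ with $Y_0=0$ satisfies
\begin{equation}\label{bern}
\bP\big(\sup_s|Y_s|\ge\xi,\ \langle Y\rangle_\infty\le v\big)\le2e^{-\xi^2/(2v)}.
\end{equation}
If $X$ is a centered random variable with $0<\|X\|_4\le K\|X\|_2$, then $\|\xi+X\|_4\le2K\|\xi+X\|_2$ for every $\xi\in\bR$. Hence, by the Paley--Zygmund inequality,
\begin{equation}\label{PZ}
\bP\big(|\xi+X|\ge\tfrac12\|X\|_2\big)\ge(32K^4)^{-1}.
\end{equation}

\subsection{Properties of the solution}

We use the coordinates $z=(a,b)$ given by $a=(t+x)/\sqrt8$ and $b=(t-x)/\sqrt8$, and we write $z\le z'$ for the coordinatewise order. In these coordinates $\frac12W$ is a standard white noise, which we call $W$ from now on. The equation becomes
\begin{equation}\label{eq-null}
u(z)=w(z)+M(z),\qquad M(z)=\int_{\Gamma(z)}|u|^\alpha\,dW,\qquad w(a,b)=f(a)+g(b),
\end{equation}
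for $z\in\Pi$, where $f,g$ are continuous and $\Gamma(z)=\{z'\in\Pi;\,z'\le z\}$. For the \emph{Cauchy problem} \eqref{SWE}, $\Pi=\{a+b\ge0\}$. We also need the \emph{Goursat problem}, which is \eqref{eq-null} with $\Pi=[0,\infty)^2$. Statements that name neither problem apply to both.

A jointly measurable field $X$ is called \emph{causal} if each $X(z)$ is determined by the noise in $\Gamma(z)$. Suppose that $X$ is causal and $\bE\int X^2<\infty$. Then $\int X\,dW$ is an It\^o--Walsh integral whichever of $a$, $b$ or $a+b$ is taken as time, and the three integrals coincide \cite{CW75}. Indeed, this is clear when $X$ is constant on each cell of a grid and determined by the noise below the lower left corner of the cell, and such fields are dense. We also use locality: two stochastic integrals agree almost surely on the event where their integrands agree.

By Picard iteration, $u_N$ is causal. Let $\chi(z)$ be the indicator of $\{\sup_{\Gamma(z)}|u_N|<N\wedge N'\}$. By locality,
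\[
\bE\big[\chi(z)|u_N(z)-u_{N'}(z)|^2\big]\le C_{N'}\int_{\Gamma(z)}\bE\big[\chi\,|u_N-u_{N'}|^2\big].
\]
Gronwall's lemma gives $u_N=u_{N'}$ on $\{\chi=1\}$. Hence \eqref{def-D} defines a continuous field $u$ on a relatively open set $\cD\subset\Pi$, and $z\in\cD$ implies $\Gamma(z)\subset\cD$. On $\cD$ we set $M=u-w$.

For $z_0=(a_0,b_0)\in\Pi$, let $\cH(z_0)$ be the completed $\sigma$-field generated by the noise outside the quadrant $(a_0,\infty)\times(b_0,\infty)$.

\begin{lemma}\label{lem-restart}
Let $z_0\in\Pi$ and $\ell_1,\ell_2,a_1,b_1>0$. Put
\[
\iota(a,b)=z_0+(\ell_1a,\ell_2b),\qquad \tilde u=(\ell_1\ell_2)^{\beta/2}\,u\circ\iota.
\]
The event $\{\iota(a_1,0)\in\cD,\ \iota(0,b_1)\in\cD\}$ belongs to $\cH(z_0)$. On this event, conditionally on $\cH(z_0)$, the restriction of $\tilde u$ to $[0,a_1]\times[0,b_1]$, together with its domain, has the law of the maximal solution of the Goursat problem with data
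\[
\tilde w(a,b)=\tilde u(a,0)+\tilde u(0,b)-\tilde u(0,0).
\]
\end{lemma}

\begin{proof}
The first claim follows from causality. For $(a,b)\ge z_0$, additivity of the integral gives
\[
u_N(a,b)=u_N(a,b_0)+u_N(a_0,b)-u_N(a_0,b_0)+\int_{[a_0,a]\times[b_0,b]}\sigma_N(u_N)\,dW.
\]
The first three terms on the right are $\cH(z_0)$-measurable, and the noise in the integral is independent of $\cH(z_0)$. On the event in question, for all large $N$, we have $u_N=u$ and $|u_N|<N$ on the backward cones of $\iota(a_1,0)$ and $\iota(0,b_1)$. Uniqueness for the truncated equations now proves the lemma when $\ell_1=\ell_2=1$. In general, the change of variables multiplies the noise by $(\ell_1\ell_2)^{1/2}$. This factor is absorbed by the normalization of $\tilde u$, because $\beta(\alpha-1)=1$.
\end{proof}

\subsection{The bracket of the solution}

Define
\[
\mu(dz)=|u(z)|^q1_\cD(z)\,dz,\qquad V(z)=\mu(\Gamma(z)).
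\]
Up to the exit from $\cD$, the process $a\mapsto M(a,b)$ is a continuous local martingale with bracket $V(a,b)$, and so is $b\mapsto M(a,b)$.

\begin{lemma}\label{lem-mart}
Let $z=(a_1,b_1)\in\Pi$.
\begin{enumerate}[{\rm a)}]
\item For $v,\xi>0$,
\[
\bP\Big(z\in\cD,\ V(z)\le v,\ \sup_{\Gamma(z)}|M|>\xi\Big)\le4e^{-\xi^2/(18v)}.
\]
\item For $p\ge1$, $r,K>0$ and $\xi\in\bR$,
\[
\bP\Big(z\in\cD,\ V(z)\le4r^2,\ \mu\big\{(a,b)\in\Gamma(z);\,|\xi+M(a,b_1)|\le \tfrac{2r}K\big\}>\tfrac{r^2}8\Big)\le C_pK^{-p}.
\]
The same holds with $M(a_1,b)$ in place of $M(a,b_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=\sigma_N(u_N)1_{\Gamma(z)}$. By letting $N\to\infty$, we see that it suffices to prove both bounds with $\mu$ replaced by $X^2dz$, with $M(z')$ replaced by $M^X(z')=\int_{\{\cdot\le z'\}}X\,dW$, and without the condition $z\in\cD$.

a) Cover $\Gamma(z)$ by a finite square dyadic grid. Let $\chi$ be the indicator of the union of those cells for which $|M^X|\le\xi$ at every grid point less than or equal to the lower left corner. Then $\chi X$ is causal, so
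\[
Y^1_s=\int_{\{a\le s\}}\chi X\,dW\qquad\text{and}\qquad Y^2_s=\int_{\{b\le s\}}\chi X\,dW
\]
are martingales with brackets at most $\int X^2$. Suppose that $|M^X|>\xi$ at some grid point, and let $(a,b)$ be a minimal such point. Then $\chi=1$ on the cells to the lower left of $(a,b)$, and $\chi=0$ on the cells to its upper right. Therefore
\[
M^X(a,b)=Y^1_a+Y^2_b-Y^1_\infty,
\]
and one of $\sup|Y^1|$, $\sup|Y^2|$ exceeds $\xi/3$. Apply \eqref{bern} and refine the grid.

b) The measure in question equals $\int1_{\{|\xi+Y_a|\le2r/K\}}\,d\langle Y\rangle_a$, where $Y_a=M^X(a,b_1)$. By the Dambis--Dubins--Schwarz theorem, on $\{\int X^2\le 4r^2\}$ it is at most the time that a Brownian motion spends in a fixed interval of length $4r/K$ before time $4r^2$. The Brownian local times at time $4r^2$ have $L^p(\Omega)$-norm at most $C_pr$. So this occupation time has norm at most $C_pr^2/K$, and Markov's inequality applies.
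\end{proof}

\begin{lemma}\label{lem-crit}
Almost surely, $\cD=\{z\in\Pi;\,V(z)<\infty\}$.
\end{lemma}

\begin{proof}
Clearly $V<\infty$ on $\cD$. For an integer $v$, consider the causal field $X=|u|^\alpha1_{\cD\cap\{V<v\}}$. By Lemma \ref{lem-mart}a), every moment of $X(z)$ is locally bounded in $z$. By the Burkholder--Davis--Gundy (BDG) inequality and Kolmogorov's criterion, $\int_{\Gamma(z)}X\,dW$ has a continuous version on $\Pi$. By locality, it agrees with $M$ on the relatively open set $\cD\cap\{V<v\}$. Hence, almost surely, $u$ is bounded on $\cD\cap\Gamma(z)$ for every $z$ with $V(z)<\infty$.

Now let $z\notin\cD$ and $N>\sup_{\Gamma(z)}|w|$. Among the points of $\Gamma(z)$ where $|u_N|\ge N$, choose $z'$ with the smallest value of $a+b$. It is not on the boundary of $\Pi$, where $u_N=w$. For small $s>0$, the point $z'-(s,s)$ lies in $\cD$, and $u=u_N$ there. Thus $\sup_{\cD\cap\Gamma(z)}|u|\ge N$. As $N$ is arbitrary, $V(z)=\infty$.
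\end{proof}

Lemma \ref{lem-crit} allows the following construction, which we call \emph{stopping $\Gamma(z)$ at level $v$}. The function $s\mapsto\mu(\Gamma(z)\cap\{a+b\le s\})$ is continuous with values in $[0,\infty]$, since the compact set in this expression lies in $\cD$ whenever its mass is finite. Let $\tau\le\infty$ be the first time that this function reaches $v$, and put
\[
D=\Gamma(z)\cap\{a+b\le\tau\},\qquad \hM(z')=\int_{\Gamma(z')\cap D}|u|^\alpha\,dW.
\]
Then $D\subset\cD$ and $u=w+\hM$ on $D$. Moreover, for $p\ge2$,
\begin{equation}\label{stop}
\mu(D)=V(z)\wedge v,\qquad \bE\hM(z')^2=\bE\mu(\Gamma(z')\cap D),\qquad \bE|\hM(z')|^p\le C_p\bE\big[\mu(D)^{p/2}\big].
\end{equation}

\begin{lemma}\label{lem-small}
\begin{enumerate}[{\rm a)}]
\item There are $v_*,C>0$, depending only on $\alpha$, such that for the Goursat problem
\[
\bE\big[(V(1,1)\wedge v_*)^2\big]\le C[w]_{S_1}^{2q}.
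\]
In particular, $\bP((1,1)\notin\cD)\le\bP(V(1,1)\ge v_*)\le C[w]_{S_1}^{2q}$.
\item Consider the Cauchy problem. Let $\Gamma^\delta(z)$ be the set of points of $\Gamma(z)$ whose time coordinate $t$ is smaller than that of $z$ by at least $\delta$. For $z\in\Pi\cap[-L,L]^2$, $\delta>0$, $r\ge1$ and $p\ge2$,
\[
\bP\big(\mu(\Gamma^\delta(z))\le r^2,\ z\notin\cD\big)\le C(\delta r^{\alpha-1})^p,
\]
where $C$ depends on $(p,L,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Stop $S_1$ at level $v_*$. Since $\mu(D)\le[w+\hM]_{S_1}^q$, relation \eqref{stop} gives
\[
\bE[\mu(D)^2]\le C[w]_{S_1}^{2q}+C\bE[\mu(D)^q]\le C[w]_{S_1}^{2q}+Cv_*^{q-2}\bE[\mu(D)^2].
\]
It remains to choose $v_*$ so that $Cv_*^{q-2}\le1/2$.

b) Stop $\Gamma(z)$ at level $2r^2$. On the event considered, $\mu(D)=2r^2$, and so
\[
\int_{\Gamma(z)\setminus\Gamma^\delta(z)}|w+\hM|^q\ge r^2.
\]
The domain of integration has area at most $\delta^2$. By \eqref{stop}, the left side has $L^{p/2}(\Omega)$-norm at most $C\delta^2r^q$. Now use Markov's inequality.
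\end{proof}

\subsection{Growth of the bracket}

For $z=(a,b)\le z'=(a',b')$, let $d(z,z')=\sqrt{(a'-a)(b'-b)}$. Up to a constant factor, this is the proper time from $z$ to $z'$. The next result says that little proper time remains once the bracket is large. It allows the data to have arbitrarily tall peaks, provided that they are thin.

\begin{proposition}\label{prop-growth}
Let $z\le z'$ be points of $\Pi$ with $\Gamma(z')\subset I\times J$, where $I,J$ are intervals of length at most $L$. Let $R>0$ satisfy
\begin{equation}\label{hyp-R}
\int_I(|f|-R)_+^q\,da+\int_J(|g|-R)_+^q\,db\le R^2.
\end{equation}
Let $\e\in(0,1)$ and $p,\Lambda\ge1$. If $d(z,z')\ge(\Lambda^{1-\e}R)^{1-\alpha}$, then
\[
\bP\big(V(z)\ge\Lambda^2R^2,\ z'\in\cD\big)\le C\Lambda^{-p},
\]
where $C$ depends only on $(\alpha,L,\e,p)$.
\end{proposition}

\begin{proof}
We may assume that $\Lambda$ is large in terms of $(\alpha,L,\e)$. For $s\in[0,1]$ and $n\ge0$, put
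\[
z_s=(a_s,b_s)=z+s(z'-z),\qquad r_n=2^n\Lambda R,\qquad K_n=(2^n\Lambda)^\theta,
\]
where $\theta=\min\{1/(4q),\,\e(\alpha-1)/(6\alpha)\}$. Let $T_n=\{s\in[0,1];\,r_n^2\le V(z_s)<4r_n^2\}$. On the event to be estimated, the sets $T_n$ cover $[0,1]$.

Write $r=r_n$ and $K=K_n$. We call $s\in T_n$ \emph{regular} if $\sup_{\Gamma(z_s)}|M|\le Kr$ and each of the sets
\begin{align*}
\Sigma_1&=\{(a,b)\in\Gamma(z_s);\ |g(b_s)+M(a,b_s)|\le2r/K\},\\
\Sigma_2&=\{(a,b)\in\Gamma(z_s);\ |f(a_s)+M(a_s,b)|\le2r/K\}
\end{align*}
has $\mu$-measure at most $r^2/8$. By Lemma \ref{lem-mart} and Fubini's theorem, the expected Lebesgue measure of the set of irregular $s\in\bigcup_nT_n$ is at most $C\sum_nK_n^{-p/\theta}\le C\Lambda^{-p}$. By Markov's inequality, it is enough to show that the regular $s$ have total measure at most $1/2$ when $z'\in\cD$.

Fix a regular $s\in T_n$. Let $m(a,b)=|f(a)|\vee|g(b)|$ and $\Sigma_3=\Gamma(z_s)\cap\{m>r/K\}$. As $\Lambda$ is large, $r/K\ge2R$. On $\Sigma_3$ we therefore have
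\[
|u|\le2m+Kr\le3K^2m\le6K^2(m-R).
\]
By \eqref{hyp-R} and the choice of $\theta$, it follows that $\mu(\Sigma_3)\le(6K^2)^qLR^2\le r^2/4$. Consequently, the set $\Sigma=\Gamma(z_s)\setminus(\Sigma_1\cup\Sigma_2\cup\Sigma_3)$ has $\mu(\Sigma)\ge r^2/2$. Every $(a,b)\in\Sigma$ satisfies
\begin{equation}\label{three}
|u(a,b)|\le3Kr,\qquad |u(a,b_s)|\ge r/K,\qquad |u(a_s,b)|\ge r/K.
\end{equation}

Consider the integrals over the two lightlike edges of $\Gamma(z_s)$ that meet at $z_s$:
\[
P=\int|u(a,b_s)|^q\,da=\partial_bV(z_s),\qquad Q=\int|u(a_s,b)|^q\,db=\partial_aV(z_s).
\]
By \eqref{three}, the projections of $\Sigma$ on the two axes are contained in sets of measure at most $(K/r)^qP$ and $(K/r)^qQ$. The area of $\Sigma$ is at most the product of these numbers, so
\[
\frac{r^2}2\le\mu(\Sigma)\le(3Kr)^q(K/r)^{2q}PQ.
\]
By the inequality between arithmetic and geometric means,
\[
\frac{d}{ds}V(z_s)\ge2d(z,z')\sqrt{PQ}\ge c\,d(z,z')K^{-3\alpha}r^{1+\alpha}.
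\]
The function $V(z_s)$ is non-decreasing, and it increases by at most $3r^2$ on $T_n$. Hence the regular points of $T_n$ have measure at most
\[
C\,d(z,z')^{-1}K_n^{3\alpha}r_n^{1-\alpha}\le C\Lambda^{-\e(\alpha-1)/2}\,2^{-n(\alpha-1)/2}.
\]
For large $\Lambda$, the sum over $n$ is at most $1/2$.
\end{proof}

\subsection{Uniform estimates for the Goursat problem}

The constants in this subsection do not depend on the data $w$. We begin with large data.

\begin{lemma}\label{lem-large}
For every $\rho\in[\frac12,1)$ there are $A_0,p_0>0$ such that, for the Goursat problem, $[w]_{S_\rho}\ge A_0$ implies $\bP((1,1)\notin\cD)\ge p_0$.
\end{lemma}

\begin{proof}
{\bf Step 1.} We choose a window in which the size of the data changes little. For $t\in[\rho,1]$, let $R(t)$ be the unique positive solution of
\[
\int_{S_t}(|w|-R)_+^q=R^2.
\]
The function $R(\cdot)$ is finite and non-decreasing, and $A_0\le R(\rho)+R(\rho)^{1/\alpha}$. Put $t_k=1-(1-\rho)2^{-k}$. Since $R(1)<\infty$, there is a first $k\ge0$ with $R(t_{k+1})\le2^\beta R(t_k)$. Set
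\[
t=t_k,\qquad t'=t_{k+1},\qquad \ell=(t'-t)/2,\qquad R=R(t),\qquad R'=R(t').
\]
Then $R\ge2^{k\beta}R(\rho)$, so
\[
\ell R^{\alpha-1}\ge\Theta\coloneqq\tfrac14(1-\rho)R(\rho)^{\alpha-1}.
\]
We can make $\Theta$ as large as we wish by increasing $A_0$. In particular, we assume that $\Theta\ge1$, and hence $R\ge1$.

\medskip

{\bf Step 2.} We apply Proposition \ref{prop-growth}. On $S_{t'}$, let $f(a)$ be the mean of $w(a,\cdot)$, let $\bar g(b)$ be the mean of $w(\cdot,b)$, and let $\bar w$ be the mean of $w$. Then $w=f+g$ with $g=\bar g-\bar w$. Since $t'\ge1/2$, Jensen's inequality gives
\[
\int_0^{t'}(|f|-R')_+^q\le2R'^2,\qquad\int_0^{t'}(|\bar g|-R')_+^q\le2R'^2,\qquad|\bar w|\le3R'.
\]
So \eqref{hyp-R} holds with $R_1=2^{\beta+2}R\ge4R'$ in place of $R$. Let $\Lambda\ge1$, $z=(t+\ell,t+\ell)$, $z'=(t',t')$ and $F=\{V(z)<\Lambda^2R_1^2\}$. As $d(z,z')=\ell\ge R^{1-\alpha}$, we obtain
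\begin{equation}\label{large1}
\bP\big(F^c\cap\{(1,1)\in\cD\}\big)\le C_1\Lambda^{-5},
\end{equation}
where $C_1$ depends only on $\alpha$.

\medskip

{\bf Step 3.} We show that, with $c_1>0$ depending only on $\alpha$,
\begin{equation}\label{large2}
\bP(F^c)\ge c_1\Lambda^{-4}
\end{equation}
as soon as $\Theta$ is large in terms of $\Lambda$. We may assume that $\bP(F^c)\le1/4$.

If $V(t,t)\le R^2/40$, then $\sup_{S_t}|M|>R$, since otherwise $V(t,t)\ge\int_{S_t}(|w|-R)_+^q=R^2$. By Lemma \ref{lem-mart}a), this has probability at most $4e^{-40/18}<1/2$. Now stop $\Gamma(z)$ at level $\Lambda^2R_1^2$. On $F$ we have $D=\Gamma(z)$. Hence, for $y\in[t,t+\ell]^2$, relation \eqref{stop} gives
\[
\bE\hM(y)^2\ge R^2/160,\qquad\|\hM(y)\|_4\le C\Lambda R.
\]
By \eqref{PZ}, $\bP(|w(y)+\hM(y)|\ge R/30)\ge2c_1\Lambda^{-4}$ for a suitable $c_1\le1/4$. On $F$ we have $w+\hM=u$, and
\[
\frac1{\ell^2}\int_{[t,t+\ell]^2}\bP\big(F\cap\{|u(y)|\ge R/30\}\big)\,dy\le\frac{\Lambda^2R_1^2}{\ell^2(R/30)^q}\le C\Lambda^2\Theta^{-2}.
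\]
Thus $\bP(F^c)\ge2c_1\Lambda^{-4}-C\Lambda^2\Theta^{-2}$, which proves \eqref{large2}.

To finish, choose $\Lambda$ so that $p_0=c_1\Lambda^{-4}-C_1\Lambda^{-5}>0$, then choose $A_0$, and subtract \eqref{large1} from \eqref{large2}.
\end{proof}

A shift of the noise now removes the assumption that the data are large.

\begin{proposition}\label{prop-unif}
For every $\rho\in[\frac12,1)$ and $\eta>0$ there is $p(\rho,\eta)>0$ such that, for the Goursat problem, $[w]_{S_\rho}\ge\eta$ implies $\bP((1,1)\notin\cD)\ge p(\rho,\eta)$.
\end{proposition}

\begin{proof}
Let $\rho'=(1+\rho)/2$, and let $A_0,p_0$ be the constants of Lemma \ref{lem-large} for $\rho'$. We may assume that $[w]_{S_{\rho'}}\le A_0$. By the symmetry $(u,w,W)\mapsto(-u,-w,-W)$, we may also assume that $[w_+]_{S_\rho}\ge\eta/2$. As long as $(s,\rho')\in\cD$, define
\[
Y_s=\int_0^{\rho'}M(s,b)\,db=\int_{[0,s]\times[0,\rho']}(\rho'-b)|u|^\alpha\,dW.
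\]
Let $E=\{(1,1)\notin\cD\}$. For $m>0$, let $E_m$ be the event that $(s,\rho')\in\cD$ and $Y_s>m$ for some dyadic $s\in[0,\rho]$.

\medskip

{\bf Step 1.} We show that $\bP(E)\ge p_0\bP(E_m)$ if $m$ is large in terms of $\rho$. Fix $s\le\rho$, and suppose that $(s,\rho')\in\cD$ and $Y_s>m$. If $(s,1)\notin\cD$, then $E$ occurs. Otherwise, apply Lemma \ref{lem-restart} to $[s,1]\times[0,1]$. Before rescaling, the new data are $w(a,b)+M(s,b)$. Their integral over $[s,\rho']\times[0,\rho']$ is at least $(\rho'-\rho)m-A_0$. The rescaling maps this set into $S_{\rho'}$, and it changes norms by a factor bounded below in terms of $\rho$. For large $m$, Lemma \ref{lem-large} therefore gives $\bP(E\,|\,\cH(s,0))\ge p_0$. Decomposing according to the first such $s$ in a finite dyadic grid, and refining the grid, proves the claim. We fix such an $m$.

\medskip

{\bf Step 2.} We bound $\bP(E\cup E_m)$ from below. For a small $v>0$, let
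\[
\tau=\rho\wedge\inf\{s;\ (s,\rho')\notin\cD\text{ or }\langle Y\rangle_s\ge v\},\qquad k=(m+3\sqrt v)/v.
\]
Since $\langle Y\rangle_\tau\le v$, the variable $Y_\tau$ is well defined, and $Z=\exp(kY_\tau-\frac12k^2\langle Y\rangle_\tau)$ satisfies $\bE Z=1$ and $\bE Z^2\le e^{k^2v}$. By Girsanov's theorem with $a$ as time,
\[
d\widetilde W=dW-k(\rho'-b)_+|u|^\alpha1_{\{a<\tau\}}\,da\,db
\]
is a white noise under $\widetilde\bP=Z\bP$. For $z\in S_\rho$, put $\widetilde M(z)=\int_{\Gamma(z)}1_{\{a<\tau\}}|u|^\alpha\,d\widetilde W$. Its bracket is at most
\[
\mu(S_\rho\cap\{a<\tau\})\le v'\coloneqq v/(\rho'-\rho)^2,
\]
so that $\widetilde\bE\,[\widetilde M]_{S_\rho}^q\le Cv'^\alpha$.

The shift is non-negative. Hence, on $\{\tau=\rho\}$, we have $u\ge w+\widetilde M$ almost everywhere on $S_\rho$, and
\[
\eta/2\le[w_+]_{S_\rho}\le v'^{1/q}+[\widetilde M]_{S_\rho}.
\]
We can therefore choose $v$, depending only on $(\alpha,\rho,\eta)$, so that $\widetilde\bP(\tau=\rho)\le1/4$.

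On $\{\tau<\rho\}\setminus E$ we have $\langle Y\rangle_\tau=v$. Under $\widetilde\bP$, the variable $Y_\tau-k\langle Y\rangle_\tau$ is centered with variance at most $v$, so it exceeds $-3\sqrt v$ with probability at least $8/9$. When both events occur, $Y_\tau>m$, and $E_m$ holds by continuity. Thus $\widetilde\bP(E\cup E_m)\ge1/2$. By the Cauchy--Schwarz inequality and Step 1,
\[
\tfrac14e^{-k^2v}\le\bP(E\cup E_m)\le(1+1/p_0)\,\bP(E).\qedhere
\]
\end{proof}

\begin{remark}\label{rem-occurs}
We can now justify the claims about $\Omega_*$ made in the introduction. If $u$ vanishes on $\cD$, then $V=0$, so $\cD=\Pi$, $M=0$ and $w=0$. Hence, for non-zero data, there is $z_0$ such that $\bP(z_0\in\cD,\,u(z_0)\ne0)>0$. Lemma \ref{lem-restart} and Proposition \ref{prop-unif} then give $\bP(z_0+(1,1)\notin\cD)>0$. If the data are periodic, translating this event by large multiples of the period gives infinitely many independent events of the same probability, so $\bP(\Omega_*)=1$.
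\end{remark}

\subsection{The blow-up curve inside a rectangle}

Our first statement prevents the blow-up curve from following the spacelike diagonal of a rectangle.

\begin{proposition}\label{prop-bend}
There is $p_1>0$, depending only on $\alpha$, with the following property. For every $z_0$ and every map $\iota$ as in Lemma \ref{lem-restart}, almost surely,
\[
\bP\Big(\iota(\tfrac34,\tfrac18)\notin\cD\ \text{ or }\ \iota(\tfrac18,\tfrac34)\notin\cD\ \text{ or }\ \iota(\tfrac58,\tfrac58)\in\cD\ \Big|\ \cH(z_0)\Big)\ge p_1.
\]
\end{proposition}

\begin{proof}
If $\iota(\frac34,0)\notin\cD$ or $\iota(0,\frac34)\notin\cD$, the conditional probability is one. Otherwise, Lemma \ref{lem-restart} reduces the claim to a Goursat problem on $S_{3/4}$, with some data $w$ and with $\iota$ the identity. Let $Q_1=[0,\frac58]\times[0,\frac5{48}]$ and $Q_2=[0,\frac5{48}]\times[0,\frac58]$. Averaging the identity
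\[
w(a,b)=w(a,b')+w(a',b)-w(a',b')
\]
over $a',b'\in[0,\frac5{48}]$ gives $[w]_{S_{5/8}}\le C([w]_{Q_1}+[w]_{Q_2})$. By Lemma \ref{lem-small}a) and scaling, there is $\eta>0$ such that $\bP((\frac58,\frac58)\in\cD)\ge1/2$ whenever $[w]_{Q_1}$ and $[w]_{Q_2}$ are both at most $\eta$.

If $[w]_{Q_1}>\eta$, rescale $[0,\frac34]\times[0,\frac18]$ to $S_1$. This maps $Q_1$ onto $S_{5/6}$, so Proposition \ref{prop-unif} bounds $\bP((\frac34,\frac18)\notin\cD)$ from below. The case $[w]_{Q_2}>\eta$ is symmetric.
\end{proof}

The second statement separates the blow-up times on two parallel light rays.

\begin{proposition}\label{prop-sep}
There are $\eta,p_2\in(0,\frac12)$, depending only on $\alpha$, such that the following holds for the Goursat problem. If $[w]_{S_1}\le2\eta$, then $\bP((1,1)\in\cD)\ge1/2$. If in addition $[w]_{[0,1]\times[0,1/4]}\ge\eta/4$, then
\[
\bP\big((1,1)\in\cD,\ (2,1)\notin\cD\big)\ge p_2.
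\]
\end{proposition}

\begin{proof}
Let $F=\{V(1,1)<v_*\}$. By Lemma \ref{lem-small}a), $\bP(F^c)\le C\eta^{2q}$, which proves the first claim for small $\eta$. Lemmas \ref{lem-small}a) and \ref{lem-mart}a) also show that
\[
V(1,1)\le\eta^{1+\alpha}\qquad\text{and}\qquad\sup_{S_1}|M|\le\eta/8
\]
with probability tending to one as $\eta\to0$, uniformly in $w$. For small $\eta$, this event is contained in $F$, and on it the additional assumption gives $V(1,\frac14)\ge(\eta/8)^q$.

Stop $S_1$ at level $v_*$, and put
\[
X=\int_0^{1/2}\hM(1,b)\,db=\int_D(\tfrac12-b)_+|u|^\alpha\,dW.
\]
For small $\eta$, the previous paragraph gives $\bE X^2\ge c\eta^q$. By the BDG inequality and Lemma \ref{lem-small}a), $\bE X^4\le C\eta^{2q}$. Hence \eqref{PZ} provides $c_2>0$, independent of $\eta$ and $w$, such that $\bP(|\xi+X|\ge c_2\eta^\alpha)\ge c_2$ for all $\xi\in\bR$. Fix $\eta$ so small that also $\bP(F^c)\le c_2/2$.

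On $F$, apply Lemma \ref{lem-restart} to $[1,2]\times[0,1]$. The new data are $w(a,b)+M(1,b)$. Their integral over $[1,\frac32]\times[0,\frac12]$ equals $(\xi+X)/2$ for a deterministic $\xi$. Since $F$ and $X$ are $\cH(1,0)$-measurable, Proposition \ref{prop-unif} gives the second claim with $p_2=\frac12c_2\,p(\frac12,\frac12c_2\eta^\alpha)$.
\end{proof}

\section{Proofs of the main results}\label{sec-main}

From now on, $u$ solves the Cauchy problem. The blow-up times along light rays are
\[
\phi(b)=\sup\{a;\,(a,b)\in\cD\},\qquad\psi(a)=\sup\{b;\,(a,b)\in\cD\}.
\]
Both functions are non-increasing. A point $(a,b)\in\Pi$ belongs to $\cD$ if and only if $a<\phi(b)$, or equivalently $b<\psi(a)$. On $\Omega_*$, we parametrize the blow-up curve by
\[
Z(x)=(A(x),B(x))=\Big(\frac{\zeta(x)+x}{\sqrt8},\frac{\zeta(x)-x}{\sqrt8}\Big).
\]
The function $A$ is non-decreasing, $B$ is non-increasing, and for $x<y$,
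\begin{equation}\label{lam}
\lambda(x,y)^2=8\,(A(y)-A(x))\,(B(x)-B(y)).
\end{equation}
Since $Z(x)\notin\cD$, while $Z(x)-(s,s)\in\cD$ for small $s>0$, we have
\begin{equation}\label{phiA}
\phi(b)\ge A(x)\ \text{ if }b<B(x),\qquad\phi(b)\le A(x)\ \text{ if }b\ge B(x).
\end{equation}
The same relations hold for $\psi$, with $A$ and $B$ exchanged.

\subsection{Lightlike blow-up---Proof of Theorem \ref{thm-null}}

Fix an integer $L\ge1$, and let $\phi_L=\phi\wedge L$. On $[-L,L]$, this function takes values in $[-L,L]$. Divide $[-L,L]$ into intervals of length $8^{-j}$, said to be of generation $j$. For such an interval $I=[b_1,b_2]$, set
\[
\Delta_I=\phi_L(b_1)-\phi_L(b_2),\qquad\lambda_I=\sqrt{|I|\Delta_I}.
\]
Let $\cL_j$ be the sum of $\lambda_I$ over generation $j$.

\medskip

{\bf Step 1.} We compare an interval with its eight children. If $\Delta_I>0$, let
\[
\Phi(s)=\frac{\phi_L(b_1+s|I|)-\phi_L(b_2)}{\Delta_I},\qquad\pi_k=\Phi\big(\tfrac{k-1}8\big)-\Phi\big(\tfrac k8\big),\quad k=1,\dots,8.
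\]
Then $(\pi_k)$ is a probability vector, and the children $I'$ of $I$ satisfy
\[
\sum_{I'}\lambda_{I'}=\lambda_I\sum_{k=1}^8\sqrt{\pi_k/8}.
\]
The last sum is at most $1$, with equality only for the uniform vector. By compactness, it is at most $1-c_0$, for an absolute constant $c_0>0$, whenever
\begin{equation}\label{bent}
\max_k\big|\Phi(\tfrac k8)-(1-\tfrac k8)\big|\ge\tfrac1{16}.
\end{equation}

Call $I$ \emph{interior} if $-b_1\le\phi(b_2)<\phi(b_1)\le L$. Enumerate the pairs of rational numbers. If $I$ is interior, select the first pair $(a_1,a_2)$ such that
\[
\phi(b_2)\le a_2\qquad\text{and}\qquad|a_i-\phi(b_i)|\le\Delta_I/16\quad\text{for }i=1,2.
\]
Let $F$ be the event that $I$ is interior and that a given pair $(a_1,a_2)$ is selected. If $F$ is not empty, then $a_2<a_1$ and $z_0=(a_2,b_1)\in\Pi$. The variable $\phi(b_1)$ is determined by the noise in $\{b\le b_1\}$. The event $\{\phi(b_2)\le a_2\}$, and the value of $\phi(b_2)$ on it, are determined by the noise in $\{a\le a_2\}$. Hence $\lambda_I1_F$ is $\cH(z_0)$-measurable.

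Apply Proposition \ref{prop-bend} to the rectangle $[a_2,a_1]\times[b_1,b_2]$. On $F$, its three alternatives imply respectively
\[
\Phi(\tfrac18)\le\tfrac34+\tfrac1{16},\qquad\Phi(\tfrac34)\le\tfrac18+\tfrac1{16},\qquad\Phi(\tfrac58)\ge\tfrac58-\tfrac1{16}.
\]
Each of these implies \eqref{bent}. Summing over the rational pairs, we find that
\begin{equation}\label{contract}
\bE\Big[1_{\{I\text{ interior}\}}\sum_{I'}\lambda_{I'}\Big]\le(1-c_0p_1)\,\bE\big[1_{\{I\text{ interior}\}}\lambda_I\big].
\end{equation}

\medskip

{\bf Step 2.} We iterate \eqref{contract}. Suppose that $I$ is of generation $j$, is not interior, and has $\Delta_I>0$. Then either $\phi(b_2)<L<\phi(b_1)$ or $(-b_1,b_2)\notin\cD$. The first case occurs for at most one $I$. The point $(-b_1,b_2)$ has time coordinate $\sqrt2\,8^{-j}$, so the second case has probability at most $C8^{-j}$, by Lemma \ref{lem-small}b) with $r=1$. The expected number of such intervals is therefore bounded uniformly in $j$. Each has $\lambda_I\le(2L8^{-j})^{1/2}$, and so
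\[
\bE\cL_{j+1}\le(1-c_0p_1)\,\bE\cL_j+C8^{-j/2}.
\]
Choose $\gamma\in(0,\frac14)$ with $8^{-2\gamma}>1-c_0p_1$. This choice depends only on $\alpha$, and it gives $\bE\cL_j\le C8^{-2\gamma j}$. By Markov's inequality and the Borel--Cantelli lemma, almost surely, for every $L$,
\begin{equation}\label{Lj}
\sup_j8^{\gamma j}\cL_j<\infty.
\end{equation}

\medskip

{\bf Step 3.} We prove a). On $\Omega_*$, choose $L$ so that $|A|,|B|\le L-2$ on $[-T,T]$. Choose $j$ with $8^{-j-1}<\delta\le8^{-j}$. Each interval $[B(y_i),B(x_i)]$ has length less than $8^{-j}$. It is therefore contained in $(b_1,b_2]$, where $[b_1,b_2]=I\cup I'$ is a union of two adjacent intervals of generation $j$. Assign $i$ to one such pair.

For the indices assigned to a given pair, the intervals $[B(y_i),B(x_i)]$ do not overlap. Neither do the intervals $[A(x_i),A(y_i)]$, and by \eqref{phiA} these lie in $[\phi_L(b_2),\phi_L(b_1)]$. By \eqref{lam} and the Cauchy--Schwarz inequality, these indices contribute at most
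\[
\sqrt{8\cdot2\cdot8^{-j}(\Delta_I+\Delta_{I'})}\le4(\lambda_I+\lambda_{I'}).
\]
Hence $\sum_i\lambda(x_i,y_i)\le8\cL_j$, and a) follows from \eqref{Lj}.

\medskip

{\bf Step 4.} We prove b). Call the interval $[x,y]=[(k-1)2^{-n},(k+2)2^{-n}]$ \emph{exceptional} if $\lambda(x,y)>2^{-n(1+\gamma/2)}$. For fixed $n\ge2$, the intervals of this form split into three non-overlapping families. By a), at most $C2^{n(1-\gamma/2)}$ of those contained in $[-T,T]$ are exceptional. Let $\cE$ be the set of points that lie in exceptional intervals for infinitely many $n$. Covering $\cE$ by these intervals shows that its Hausdorff dimension is at most $1-\gamma/2$.

By \eqref{lam}, $\lambda$ increases when the interval is enlarged. So, for $x\notin\cE$,
\begin{equation}\label{flat}
\lambda(x-h,x+h)=O(h^{1+\gamma/2})\quad\text{as }h\downarrow0.
\end{equation}
It follows that the slope $(\zeta(x+h)-\zeta(x-h))/(2h)$ tends to $1$ in absolute value. Being continuous in $h$, it converges to $1$ or to $-1$. This slope is the average of the two one-sided difference quotients, which lie in $[-1,1]$. Both must therefore converge to the same limit. \qed

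\subsection{No light segments---Proof of Theorem \ref{thm-seg}}

Let $\eta$ and $p_2$ be as in Proposition \ref{prop-sep}.

\medskip

{\bf Step 1.} We reduce the first claim to countably many events. If it fails, then $A$ or $B$ is constant on an interval. By symmetry, it is enough to exclude that $B=b_*$ on some interval $[x_*,y]$ with $x_*<y$. Since $B(x)\to\infty$ as $x\to-\infty$, we may take $x_*$ minimal. By the analogue of \eqref{phiA} and the continuity of $A$,
\[
\psi(a)=b_*\ \text{ for }A(x_*)<a<A(y),\qquad\psi(a)>b_*\ \text{ for }a<A(x_*).
\]
Also $A(x_*)+b_*>0$. Hence there are equally spaced rationals $a_0<a_1<a_2$ with $a_0+b_*>0$ and $\psi(a_0)>\psi(a_1)=\psi(a_2)=b_*$. The function $u(a_0,\cdot)$ is bounded near $b_*$. So there are rationals $b_0\ge-a_0$ and $\ell_0>0$ for which the following event occurs:
\[
E=E_0\cap\{b_0<\psi(a_1)=\psi(a_2)<b_0+\ell_0\},
\]
where
\[
E_0=\Big\{\psi(a_0)>b_0+2\ell_0,\quad\big((a_1-a_0)\ell_0\big)^{\beta/2}\sup_{b_0\le b\le b_0+2\ell_0}|u(a_0,b)|\le\frac\eta{16}\Big\}.
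\]
We fix these five rationals and prove that $\bP(E)=0$.

\medskip

{\bf Step 2.} Let $\cH_b=\cH(a_0,b)$ for $b\ge b_0$, and note that $E_0\in\cH_{b_0}$. We claim that, for every $b\in(b_0,b_0+\ell_0)$,
\begin{equation}\label{cond}
\bP(E\,|\,\cH_b)\le1-p_2\quad\text{almost surely on }E_0\cap\{b<\psi(a_2)\}.
\end{equation}
By Lemma \ref{lem-restart}, on this event the conditional law of $u$ on $[a_0,a_2]\times[b,b+\ell_0]$ is that of the solution of a Goursat problem, whose data we now regard as fixed. For $\ell\le\ell_0$, rescale $[a_0,a_2]\times[b,b+\ell]$ to $[0,2]\times[0,1]$. The data become $w_\ell=\ell^{\beta/2}f_*+g_\ell$. Here $f_*$ comes from $u(\cdot,b)$, is a function of the first variable only, and does not depend on $\ell$. The term $g_\ell$ comes from $u(a_0,\cdot)-u(a_0,b)$, so $|g_\ell|\le\eta/8$ by the definition of $E_0$.

If $\ell_0^{\beta/2}[f_*]_{S_1}\le\eta$, take $\ell=\ell_0$. By Proposition \ref{prop-sep}, with conditional probability at least $1/2$ we have $\psi(a_1)>b+\ell_0$, and then $E$ fails.

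Otherwise, choose $\ell<\ell_0$ with $\ell^{\beta/2}[f_*]_{S_1}=\eta$. Then
\[
[w_\ell]_{S_1}\le2\eta,\qquad[w_\ell]_{[0,1]\times[0,1/4]}\ge4^{-1/q}\cdot\tfrac78\eta\ge\eta/4.
\]
By Proposition \ref{prop-sep}, with conditional probability at least $p_2$ we have $\psi(a_2)\le b+\ell<\psi(a_1)$, and again $E$ fails. This proves \eqref{cond}.

\medskip

{\bf Step 3.} The filtration $(\cH_b)$ is generated by $\cH_{b_0}$ and countably many independent Brownian motions. Hence the martingale $Y_b=\bP(E\,|\,\cH_b)$ has a continuous version. The variable $\tau=\psi(a_2)\vee b_0$ is a stopping time and $E\in\cH_\tau$, so $Y_\tau=1$ almost surely on $E$. On the other hand, letting $b\uparrow\tau$ along rationals in \eqref{cond} gives $Y_\tau\le1-p_2$ almost surely on $E$. Therefore $\bP(E)=0$, and the first claim follows.

If $\zeta$ were monotone on an interval, then by Theorem \ref{thm-null} we would have $\zeta'=1$ almost everywhere on that interval, or $\zeta'=-1$ almost everywhere on it. Since $\zeta$ is Lipschitz, this contradicts the first claim. Finally, a continuous function that is nowhere monotone has a local minimum in every interval, and a local minimum satisfies \eqref{nonchar} with $\kappa=0$. \qed

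\subsection{Blow-up rate---Proof of Theorem \ref{thm-rate}}

Both upper bounds follow from one estimate in terms of proper time.

\begin{lemma}\label{lem-upper}
Almost surely, for every integer $L\ge1$ and every $\e>0$, there is a finite random $C$ such that
\[
U(z)\le C\,d(z,z')^{-\beta-\e}\quad\text{for all }z\le z'\text{ in }\cD\cap[-L,L]^2.
\]
\end{lemma}

\begin{proof}
It suffices to treat fixed $L$ and $\e$. Let $R=1+\sup_{[-L,L]}|f|+\sup_{[-L,L]}|g|$, so that \eqref{hyp-R} holds on $[-L,L]^2$. Let $\Lambda_n=2^{n(\beta+\e/2)}$. Consider the pairs $y\le y'$ in $\Pi\cap[-L,L]^2$ that lie on the grid of mesh $4^{-n}/(8L)$ and satisfy $d(y,y')\ge2^{-n-1}$. Their number is polynomial in $2^n$.

Choose $\e'\in(0,1)$ with $(1-\e')(\beta+\e/2)>\beta$. For large $n$, Proposition \ref{prop-growth} applies to each pair with parameter $\e'$. Together with Lemma \ref{lem-mart}a), it shows that
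\[
\bP\big(V(y)\ge\Lambda_n^2R^2,\ y'\in\cD\big)+\bP\Big(V(y)\le\Lambda_n^2R^2,\ \sup_{\Gamma(y)}|M|>2^{n(\beta+\e)}\Big)
\]
decays faster than any power of $2^{-n}$, uniformly over the pairs. By the Borel--Cantelli lemma, almost surely, for all large $n$, every pair with $y'\in\cD$ satisfies $U(y)\le R+2^{n(\beta+\e)}$.

If $z\le z'$ are as in the statement and $d(z,z')\ge2^{-n}$, then both coordinates of $z'-z$ are at least $4^{-n}/(2L)$. So there is a pair as above with $z\le y\le y'\le z'$. Since $y'\in\cD$ and $U(z)\le U(y)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of part {\rm a)}]
Apply Lemma \ref{lem-upper} to the points with space-time coordinates $(t,x)$ and $((t+\zeta(x))/2,x)$.
\end{proof}

\begin{proof}[Proof of part {\rm b)}]
By a), only the lower bound remains. Fix $\theta\in(0,1)$, and let $\e>0$ be small in terms of $\theta$. We use the coordinates $(t,x)$, and $\delta$ runs through the numbers $2^{-n}$. Apply Lemma \ref{lem-small}b) with $r=\delta^{-\beta+\e}$. By the Borel--Cantelli lemma, almost surely, for every bounded set and all small $\delta$, each point $z\notin\cD$ in that set with coordinates in $\delta^2\mathbb Z$ satisfies
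\begin{equation}\label{mass}
\mu(\Gamma^\delta(z))\ge\delta^{-2\beta+2\e}.
\end{equation}

Let $x$ be non-characteristic, and write $t_*=\zeta(x)$. By Theorem \ref{thm-seg} and compactness, \eqref{nonchar} holds for all $|y-x|\le t_*+1$, possibly with a larger $\kappa<1$. Choose a grid point $z$ with space coordinate within $\delta^2$ of $x$ and time coordinate in $[t_*+\delta^2,t_*+2\delta^2]$. Then $(t_*,x)\in\Gamma(z)$, so $z\notin\cD$ and \eqref{mass} applies.

For small $\delta$, a point $(t_*-s,y)$ of $\Gamma^\delta(z)$ satisfies $s\ge\delta/2$ and $|y-x|\le s+3\delta^2$. Hence $\zeta(y)-(t_*-s)\ge cs$, and by a),
\[
|u(t_*-s,y)|^q\le Cs^{-2\beta-2-q\e}.
\]
We integrate this bound over two parts of $\Gamma^\delta(z)$. The part where $s\ge\delta^{1-\theta}$ has mass at most $C\delta^{-(1-\theta)(2\beta+q\e)}$. The part outside $\Gamma(t_*-\delta^{1+\theta},x)$ has time sections of length at most $8\delta^{1+\theta}$, so its mass is at most $C\delta^{\theta-2\beta-q\e}$. For $\e$ small enough, both masses are $o(\delta^{-2\beta+2\e})$.

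The rest of $\Gamma^\delta(z)$ lies in $\Gamma(t_*-\delta^{1+\theta},x)$ and has area at most $C\delta^{2-2\theta}$. By \eqref{mass},
\[
U(t_*-\delta^{1+\theta},x)^q\ge c\,\delta^{-2\beta-2+2\e+2\theta}=c\,\delta^{-q\beta+2\e+2\theta}.
\]
Since $U(\cdot,x)$ is non-decreasing, the lower limit of the ratio in b) is at least
\[
\frac{\beta-2(\e+\theta)/q}{1+\theta}.
\]
Let $\theta$ and $\e$ tend to zero along a sequence.
\end{proof}

\begin{proof}[Proof of part {\rm c)}]
Let $x\notin\cE$. By symmetry, we may assume that $\zeta'(x)=-1$. Then $B(x-h)-B(x)\ge ch$ for small $h$. By \eqref{lam} and \eqref{flat},
\[
A(x)-A(x-h)\le Ch^{1+\gamma}.
\]
For small $s>0$, choose $h$ with $Ch^{1+\gamma}=s/4$, and put
\[
z=Z(x)-(s,s),\qquad z'=Z(x-h)-(s/4,s/4).
\]
Both points lie in $\cD$, and $z'-z\ge(s/2,ch)$. Thus $d(z,z')\ge cs^{(2+\gamma)/(2+2\gamma)}$. The space-time coordinates of $z$ are $(\zeta(x)-\sqrt8\,s,x)$, so c) follows from Lemma \ref{lem-upper} by letting $\e\to0$.
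\end{proof}

\begin{remark}
For $u_0=1$ and $v_0=0$, the process $\zeta$ is finite and stationary. By Fubini's theorem, each fixed $x$ is then almost surely characteristic, and the solution at $x$ grows more slowly than the self-similar rate. Our argument does not identify the optimal value of $\gamma$. Nor does it show that the upper limit in Theorem \ref{thm-rate}c) is a limit.
\end{remark}

\end{document}
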